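\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\sZ}{{}^*\mathbb{Z}}
\newcommand{\sQ}{{}^*\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
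\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Global local rigidity]{Global local rigidity of 3-manifolds in bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an integer $N$, we prove that every closed oriented 3-manifold contains a link with the following property: a positive proportion of the surgeries with coefficients $1/n_1,\ldots,1/n_m$ are hyperbolic manifolds $M_n$ such that $H^1(M_n,V)=0$ for every complex local system $V$ of rank at most $N$. In particular, all representations of $\pi_1(M_n)$ into all Lie groups of dimension at most $N$ are infinitesimally rigid.

The proof is diophantine. Its main step holds for any manifold with toric boundary and any linear algebraic group: in a general Dehn filling, the coadjoint cohomology classes vanish on the Lie algebras of the Zariski closures of the core holonomies.
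\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $M$ be a closed connected oriented 3-manifold and $G$ a Lie group. The critical points of the Chern-Simons functional correspond to the representations $\rho:\pi_1(M)\to G$, and such a point is non-degenerate when $H^1(M,\Ad_\rho)=0$. Witten's stationary phase formula for quantum invariants \cite{witten} is a sum over all critical points, so in its basic form it needs all of them to be non-degenerate. March\'e and Maurin \cite{mm} call this property global local rigidity.

For representations built from the holonomy of a hyperbolic structure, there are vanishing theorems going back to Weil and Raghunathan, see \cite{mfp,hp}. They say nothing about the other representations, which can be very singular \cite{km} and can be degenerate even for small Seifert manifolds \cite{detcherry}. The closest result to ours is the main theorem of \cite{mm}. It gives the rigidity of all irreducible representations into $\SL_2(\C)$ for almost all Dehn fillings of a manifold with one boundary torus. It requires three hypotheses on the character variety of that manifold, concerning properness, reducedness and the position of the singular points.

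We show that by filling several tori one can dispense with all hypotheses. One can also treat any group, include the reducible representations, and replace $\Ad_\rho$ by an arbitrary local system.

Let $M=\cH_-\cup_\Sigma\cH_+$ be a Heegaard splitting and $c_1,\ldots,c_m$ simple closed curves on $\Sigma$. Denote by $\tau_c$ the Dehn twist along $c$. For $n\in\Z^m$, let $M_n$ be the manifold obtained by changing the gluing by
\[\phi_n=\tau_{c_1}^{n_1}\circ\cdots\circ\tau_{c_m}^{n_m}.\]
With suitable orientation conventions, $M_n$ is the result of the surgeries $1/n_i$ on the curves $c_i$, pushed to successive parallel copies of $\Sigma$.

\begin{definition}
Let $\cP$ be a finite set of non-zero polynomials in $\Z[t_1,\ldots,t_m]$. A vector $n$ of positive integers is $\cP$-admissible if $P(n)\ne0$ for all $P\in\cP$, and if $\gcd(P(n),Q(n))$ divides $n_i$ whenever $P,Q\in\cP$ involve only $t_1,\ldots,t_{i-1}$ and are coprime over $\Q$.
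\end{definition}

We allow $P=Q$ to be a constant. For any $\cP$, the vector defined by $n_i=(2^{n_{i-1}})!$ is admissible as soon as $n_0$ is large.

\begin{theorem}\label{main}
For every $N$ there is an integer $g(N)$ with the following property. Given a Heegaard splitting of genus at least $g(N)$ of a closed connected oriented 3-manifold, there are curves $c_1,\ldots,c_m$ and a finite set $\cP$ such that, for all $\cP$-admissible $n$, the manifold $M_n$ is hyperbolic and
\[H^1(M_n,V)=0\]
for every complex local system $V$ of rank at most $N$. These vectors $n$ have positive lower density in $\Z_{>0}^m$.
\end{theorem}

Since a splitting can be stabilized, the theorem applies to every $M$. Taking for $V$ the complexification of $\Ad_\rho$, a permutation representation, or $\Hom(V_1,V_2)$, we obtain:

\begin{corollary}
The manifolds $M_n$ of Theorem \ref{main} have the following properties.
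\begin{enumerate}
\item Every representation of $\pi_1(M_n)$ into a Lie group $G$ of dimension at most $N$ is infinitesimally rigid. For $G$ complex reductive, the character scheme is finite and reduced.
\item Every connected cover of degree at most $N$ is a rational homology sphere.
\item Every complex representation of $\pi_1(M_n)$ of dimension at most $2\sqrt N$ is semisimple.
\end{enumerate}
\end{corollary}

In \cite{mm}, rigidity comes from the transversality of the $A$-polynomial curve to almost all subtori. The following statement plays that role here. Let $E$ be a compact connected oriented 3-manifold bounded by $m$ tori. Choose bases $(\mu_i,\lambda_i)$ of their fundamental groups, all with the same intersection number on $\partial E$. Let $E_n$ be the filling along the slopes $\mu_i\lambda_i^{-n_i}$, so that $\lambda_i$ becomes the $i$-th core. The manifolds $M_n$ are of this form.

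\begin{theorem}\label{cores_intro}
Let $G$ be a linear algebraic group over $\Qb$ with Lie algebra $\fg$. There is a non-zero polynomial $\Delta$ such that the following holds for all $n\in\Z_{>0}^m$ with $\Delta(n)\neq0$. For every $\rho:\pi_1(E_n)\to G(\Qb)$, every cocycle $\eta:\pi_1(E_n)\to\fg^*$ and every $i$, the linear form $\eta(\lambda_i)$ vanishes on the Lie algebra of the Zariski closure of $\langle\rho(\lambda_i)\rangle$.
\end{theorem}

To prove this, we first bound the heights of the peripheral eigenvalues. For the geometric representation such a bound is due to Jeon \cite{jeon}. Our argument uses the relation in $K_2$ found in \cite{ccgls}. We then show that points of bounded height on a subvariety of a torus are generically transverse intersections with subgroups. This rests on results of Bombieri, Masser and Zannier \cite{bmz} and of Ax \cite{ax}, together with the idea of \cite{mm} that the tangent space at a point of bounded height has bounded height. For tori over $\Qb$, it is the bounded height case of a conjecture stated in \cite{bco}.

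It matters that $G$ need not be reductive. A class in $H^1(M_n,V)$ is a representation into an affine group, and we apply Theorem \ref{cores_intro} to that representation. The conclusion is a strong constraint as soon as some core has generic holonomy. To find such a core, we show that many consecutive twists $\tau_{c_i}^{n_i}$ act like generic times of Goldman's twist flows \cite{goldman}. The count of transcendence degrees used there is modelled on the predimensions of Hrushovski and Zilber \cite{zilber}. Uniformity in the representation comes from Breuillard's height gap theorem \cite{breuillard}.

Section \ref{reduction} reduces Theorem \ref{main} to two statements, which are proved in Sections \ref{handles} and \ref{dio}. Section \ref{dio} does not depend on Section \ref{handles}.

\section{Limit representations and a reduction}\label{reduction}

We argue by contradiction, on the limit of a sequence of counterexamples. Fix a non-principal ultrafilter on $\mathbb N$ and let $K$, $\sQ$, $\sZ$ be the ultrapowers of $\Qb$, $\Q$, $\Z$. We gather some conventions and standard facts.

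\begin{enumerate}
\item The field $K$ is algebraically closed. Varieties, Zariski closures and transcendence degrees have their usual meaning over $K$. The \emph{locus} of a point over a subfield $k$ is the $k$-variety of which it is a generic point. A variety or a morphism over $K$ involves finitely many coefficients, so it is the limit of a sequence of such objects over $\Qb$. Constructible properties (irreducibility, dimension, smoothness, rank) hold for the limit if and only if they hold for almost all terms. We refer to this as arguing \emph{termwise}.

\item For $x\in\GL_r(K)$ and $q\in\sZ$, the power $x^q$ is defined termwise. It lies in every algebraic group containing $x$, and algebraic homomorphisms commute with it. If $\alpha_k$ are the distinct eigenvalues of $x$, $\Pi_k$ its spectral projectors and $\nu=\log x_u$ the logarithm of its unipotent part, then
\begin{equation}\label{power}
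x^q=\Big(\sum_k\alpha_k^q\,\Pi_k\Big)\exp(q\nu).
\end{equation}

\item A vector $n\in\sZ^m$ is \emph{general} if its entries are positive and algebraically independent over $\Q$. It is \emph{admissible} if it is $\cP$-admissible for every $\cP$, in which case it is general. A \emph{representation of $E_n$} is a limit of representations of the corresponding fillings. Equivalently, it is a representation $\rho$ of $\pi_1(E)$ over $K$ with $\rho(\mu_i)=\rho(\lambda_i)^{n_i}$. Cocycles and cohomology of $E_n$ are defined termwise, so exact sequences and Poincar\'e duality are available. A \emph{longitude} is a conjugate of some $\lambda_i^{\pm1}$.

\item Let $n$ be general. Put $A=\Q[n_1,\ldots,n_m]$ and let $L$ be its fraction field. The group $\cM=K^\times\otimes\Q$, written additively, is an $A$-module. We write $[z]$ for the class of $z$. For a finite-dimensional $\Q$-subspace $F\subset\cM$, set
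\[\Rel(F)=\ker(F\otimes_\Q L\to\cM\otimes_AL).\]
A \emph{logarithm} is an $A$-linear map $\ell:\cM\to K$. We put $\ell(x)=\sum_k\ell([\alpha_k])\Pi_k$. This matrix lies in the Lie algebra $\mathfrak t(x)$ of the Zariski closure of the group generated by the semisimple part of $x$.

\item For an algebraic group $G$, let $G^+$ be the closed connected normal subgroup generated by the unipotent elements. By the theorems of Jordan and Mal'cev \cite{wehrfritz}, a virtually solvable subgroup of $\GL_d$ in characteristic $0$ has a triangularizable normal subgroup of index at most a constant $J_d$. If all its elements are semisimple, that subgroup is abelian.
\end{enumerate}

Here are the two statements on which the proof rests. The first contains Theorem \ref{cores_intro}.

\begin{theorem}\label{cores}
Let $n$ be general, let $G\subset\GL_r$ be defined over $\Qb$, and let $\rho$ be a representation of $E_n$ in $G(K)$.
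\begin{enumerate}
\item If $F$ is spanned by some eigenvalues $z_1,\ldots,z_p$ of the matrices $\rho(\lambda_i)$ and $\rho(\mu_i)$, then $\dim_L\Rel(F)\le\trdeg_LL(z_1,\ldots,z_p)$.
\item Let $\eta$ be a cocycle of $E_n$ with values in $\fg^*\otimes K$, let $\lambda$ be a longitude and $x=\rho(\lambda)$. Then $\eta(\lambda)$ vanishes on $\log x_u$, and on $\ell(x)$ for every logarithm $\ell$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{handle}
Let $r,J$ be integers. Every Heegaard surface whose genus is large enough in terms of $r$ and $J$ carries curves $c_1,\ldots,c_m$ such that $M_n$ is hyperbolic when all $n_i$ are large, and such that the following holds.

Let $n\in\sZ^m$ be admissible and let $\rho$ be a representation of $M_n$ in $\GL_r(K)$. Let $G$ be the Zariski closure of its image and $G'\subset G$ a closed normal subgroup of index at most $J$. Then there are an algebraically closed field of definition $k\subset K$ of $G$, an irreducible closed $k$-subvariety $Z\subset G'\times G'$ stable under translation by $G^+\times G^+$, and longitudes $\lambda,\lambda'$ such that:
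\begin{enumerate}
\item $\rho(\lambda)$ is the second coordinate of a generic point of $Z$, and $\rho(\lambda')$ is the commutator of the coordinates of a generic point of $Z$.
\item Let $V$ be a composition factor of $K^r$ and $S$ the image of $G^+$ in $\GL(V)$, a semisimple group. If $G'$ acts on $S$ by inner automorphisms, then the span of the matrices $\ell(\rho(\lambda)|_V)$, for $\ell$ a logarithm, contains a Cartan subalgebra of $\Lie S$.
\end{enumerate}
\end{proposition}

These two statements leave one possibility, namely a symplectic local system with $\dim H^1=1$. It is ruled out by parity.

\begin{lemma}\label{parity}
Let $V$ be a complex local system with a flat symplectic form $\omega$ on a closed oriented 3-manifold. Then $\dim H^0(V)+\dim H^1(V)$ is even.
\end{lemma}
\begin{proof}
Choose a Riemannian metric. The bilinear pairing $(\alpha,\beta)=\int\omega(\alpha\wedge*\beta)$ on $V$-valued forms is skew-symmetric. As in \cite{bh}, consider $\square=dd^t+d^td$, where $d^t=\pm*d*$ is the transpose of $d$. This operator has the symbol of the Hodge Laplacian, equals its transpose, and commutes with $d$ and $*$. The de Rham complex is the orthogonal direct sum of the finite-dimensional generalized kernel $C^\bullet$ of $\square$ and of a subcomplex on which $\square$ is invertible.

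Hence $C^\bullet$ computes the cohomology, and each $C^j$ is symplectic, so of even dimension. The rank of $d:C^1\to C^2$ is that of the skew-symmetric form $\int\omega(\alpha\wedge d\beta)$ on $C^1$, so it is even. The quantity in the lemma equals $\dim C^0+\dim C^1-2\rk d|_{C^0}-\rk d|_{C^1}$.
\end{proof}

Fix $N$, and take the curves given by Proposition \ref{handle} for $r=(N+1)^2+1$ and $J=\max(J_N,N!)$.

\begin{proposition}\label{vanishing}
Let $n$ be admissible and let $V$ be an irreducible representation of $M_n$ over $K$ of dimension at most $N$. Let $R\subset\GL(V)$ be the Zariski closure of its image. Write $\fr=\Lie R=\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the center.
\begin{enumerate}
\item One has $H^1(M_n,\fs)=0$.
\item If $H^1(M_n,\fr)=0$, then $H^1(M_n,V)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $R$ is reductive, so after conjugation it is defined over $\Qb$. We treat both assertions together, using a Zariski-dense representation $\rho$ into $H=W\rtimes R$ and a cocycle $\eta$ with values in $\fh^*$, where $\fh=\Lie H$.

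For (1), take $W=0$, let $\rho$ be the given representation, and let $\eta$ be any cocycle with values in $\fs^*\simeq\fs$. We must show that it is a coboundary.

For (2), suppose that $\xi$ is a non-trivial cocycle with values in $V$. Take $W=V$ and let $\rho$ be the affine representation with translation part $\xi$. It is dense, because $V$ is irreducible and a reductive group of affine maps has a fixed point. Duality and the Euler characteristic give $\dim H^1(V^*)=\dim H^1(V)>0$. Let $\eta_V$ be any non-trivial cocycle with values in $V^*$. We have an exact sequence $0\to\fr^*\to\fh^*\to V^*\to0$, and $H^2(\fr^*)=H^1(\fr)^*=0$. So $\eta_V$ lifts to a cocycle $\eta$. We will prove that
\begin{equation}\label{skew}
[\eta_V]=B[\xi]\quad\text{for a skew-symmetric }B\in\Hom_R(V,V^*).
\end{equation}
By Schur's lemma, it follows that $V$ is symplectic and $\dim H^1(V^*)=1$. As $H^0(V)=0$, this contradicts Lemma \ref{parity} applied termwise.

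Consider the representation $\tilde\rho=(\eta,\rho)$ into $\fh^*\rtimes H$, and let $G$ be the closure of its image. This group acts faithfully on $V\oplus K\oplus\fh^*\oplus K$, which has dimension at most $r$. We apply Theorem \ref{cores}(2) to $\rho$ and $\eta$, and Proposition \ref{handle} to $\tilde\rho$.

{\bf Case 1:} $\fs=0$.

Only (2) needs proof. All elements of $R$ are semisimple. Let $G'$ be the preimage of a closed abelian normal subgroup of $R$ of index at most $J_N$. The image of $G$ in $(V\oplus V^*)\rtimes R$ is conjugate, by a translation defined over $k$, to $U\rtimes R$ for a submodule $U$. This submodule is the image of $G^+$. It projects onto $V$ and onto $V^*$, since $\xi$ and $\eta_V$ are non-trivial.

Let $\kappa(v,v^*)=\langle v^*,v\rangle$, an invariant quadratic form. Theorem \ref{cores}(2) says that $\kappa$ vanishes on the unipotent part of the image of any longitude, which is a translation. A generic point of $Z$ maps to a pair $((u',t'),(u,t))$, where $t,t'\in R$ commute and $(u',u)$ is generic in $U\times U$ over $k(t,t')$. The unipotent part of $(u,t)$ is the projection of $u$ to the fixed space $U^t$. The commutator of the pair is the translation by $(1-t)u'-(1-t')u$.

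Using $\lambda$ and $\lambda'$, we find that $\kappa$ vanishes on $U^t$ and on $(1-t)U$. These two spaces are orthogonal and span $U$. So $U$ is isotropic, and is therefore the graph of a skew-symmetric map $B$. As $(\xi,\eta_V)$ is a coboundary modulo $U$, we get \eqref{skew}.

{\bf Case 2:} $\fs\ne0$.

Let $G'$ consist of the elements acting on $\fs$ by inner automorphisms. Its index is at most $N!$. Let $\fb=W\rtimes\fs$, an $H$-submodule of $\fh$. Put $y=\tilde\rho(\lambda)=(\eta(\lambda),x)$. The projection to $\fr$ maps $\mathfrak t(x)$ isomorphically to $\mathfrak t(x|_V)$ and $\ell(x)$ to $\ell(x|_V)$. By Proposition \ref{handle}(2) and Theorem \ref{cores}(2), the space $\mathfrak t(x)\cap\fb$ is conjugate to a Cartan subalgebra of $\fs$, and it is annihilated by the first component of $y$.

This property is shared by every element with the same locus over $k$ as $y$. Let $U=G\cap\fh^*$, an $H$-submodule contained in $G^+$. For $u\in U(k)$, the element $uy=(u+\eta(\lambda),x)$ has the same locus as $y$. So $U$ annihilates $\mathfrak t(x)\cap\fb$, and hence the submodule it generates. That submodule is $\fb$, because $\fs V=V$.

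It follows that the restriction of $\eta$ to $\fb$ has the form $f\circ\rho$, for a regular cocycle $f:H\to\fb^*$. Since $R$ is reductive, we may subtract a coboundary and assume that $f$ vanishes on $R$. If $W=0$, this proves (1).

If $W=V$, the $V^*$-component of $f$ is $(v,t)\mapsto Bv$ for some $B\in\Hom_R(V,V^*)$, and $[\eta_V]=B[\xi]$. Translations commute, so $(v-1)f(v')=(v'-1)f(v)$ for $v,v'\in V$. Evaluating on $\theta\in\fs$, we get
\[\langle Bv',\theta v\rangle=\langle Bv,\theta v'\rangle=-\langle B\theta v,v'\rangle.\]
The vectors $\theta v$ span $V$, so $B$ is skew-symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In Proposition \ref{vanishing}, the local system $\fz$ has rank at most $N$ and finite monodromy. Assertion (2), applied to its irreducible summands, gives $H^1(\fz)=0$. Then (1) gives $H^1(\fr)=0$, and (2) gives $H^1(M_n,V)=0$.

Suppose that no finite set $\cP$ ensures the vanishing in the theorem. Exhaust the non-zero polynomials by finite sets and choose a counterexample for each. The condition $H^1\neq0$ is constructible, so we may take the local systems over $\Qb$. Passing to composition factors, we may take them irreducible. In the limit, we get an admissible $n$ and an irreducible $V$ with $H^1(M_n,V)\ne0$, a contradiction. Adding a large constant to $\cP$ ensures hyperbolicity.

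It remains to check the density. Fix a large $p_0$. For each prime $p\le p_0$, choose successively algebraically independent $a_1,\ldots,a_m\in\Z_p$, with $a_i$ divisible by $P(a)$ for all $P\in\cP$ involving only the earlier variables. These divisibilities persist near $a$. So the conditions at the primes $p\le p_0$ hold on a residue class of $\Z^m$. By Ekedahl's sieve \cite[Lemmas 20 and 21]{ps}, the vectors of this class for which no prime $p>p_0$ divides one of the relevant greatest common divisors have relative density $\prod_{p>p_0}(1-O(p^{-2}))>0$. Those with $P(n)=0$ for some $P\in\cP$ have density $0$.
\end{proof}

Some comments on the scope of Theorem \ref{main} are in order.
\begin{enumerate}
\item The rank has to be bounded. By Agol's theorem \cite{agol}, every closed hyperbolic 3-manifold has a finite cover with positive first Betti number, hence a local system with $H^1\ne0$.
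\item One may require the $n_i$ to be divisible by any given integer. So the gluing maps which produce hyperbolic manifolds with no $H^1$ in rank at most $N$ are dense in the mapping class group for the profinite topology.
\item The proof gives residue classes in which the proportion of good vectors is arbitrarily close to $1$. It does not give density $1$ in $\Z_{>0}^m$. Unlike the result of \cite{mm}, it is not effective.
\end{enumerate}

\section{Generic handles}\label{handles}

In this section we prove Proposition \ref{handle}, assuming Theorem \ref{cores}(1). We begin with a lemma on the free group $\Gamma$ with basis $f_1,\ldots,f_g$. A \emph{primitive pair} consists of two elements of some basis. A \emph{special word of length at most $l$} is either a primitive element of length at most $l$, or the commutator of a primitive pair whose members have length at most $l$.

\begin{lemma}\label{words}
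For every $r$ there is an $l$ with the following property. Let $g\ge l$, let $\rho:\Gamma\to\GL_r(K)$ have Zariski closure $G$, and let $q\in\sZ$ be positive. Denote by $\fz(w)$ the Lie algebra of the closure of $\langle\rho(w)^q\rangle$. Then $\Lie G^+$ is contained in the sum of the $\fz(w)$, for $w$ special of length at most $l$.
\end{lemma}
\begin{proof}
Call a quantity bounded if it is bounded in terms of $r$. Let $l_0$ be large and let $Q$ be the connected normal subgroup generated by the conjugates of the identity components of these closures, for $w$ special of length at most $l_0$. Its Lie algebra is the $G$-module generated by the corresponding $\fz(w)$. It is thus spanned by the $\fz(w)$ of length at most $l=l_0+2r^2$. For $w$ special of length at most $l_0$, the element $\rho(w)^q$ has finite order in $G/Q$. We must show that the identity component of $G/Q$ is a torus.

Suppose first that it is not solvable. The action of $\Gamma$ on the semisimple quotient of $\Lie(G/Q)$, of dimension $d\le r^2$, is not virtually solvable. Arguing termwise and using fact (5) of Section \ref{reduction}, we get a representation $\Gamma\to\GL_d(\Qb)$ which is not virtually solvable, and in which the eigenvalues of all primitive words of length at most $l_0$ are roots of unity. We identify words with their images.

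Breuillard's theorem \cite[Corollary 1.7]{breuillard} states that a finite set generating a subgroup of $\GL_d(\Qb)$ which is not virtually solvable admits a word $v$, of length bounded in terms of $d$, with an eigenvalue $\alpha$ of height $h(\alpha)>\varepsilon(d)>0$. Let $\Pi$ be the corresponding spectral projector of $v$. The matrix algebra spanned by $\Gamma$ is spanned by the words $u$ of length at most $d^2$ in a set of at most $d^2$ generators. Let $f$ be a generator outside this set and not occurring in $v$. The $fu$ also span the algebra, so $\Tr(fu\Pi)\ne0$ for some $u$.

The words $fuv^j$ are primitive. Hence $t_j=\Tr(fuv^j)$ has height at most $\log d$ for $0\le j\le j_0$, where $j_0\to\infty$ with $l_0$. The minimal linear recurrence of $(t_j)$ has order at most $d$, and $\alpha$ is a root of its characteristic polynomial. Its coefficients solve a non-singular Hankel system in $t_0,\ldots,t_{2d}$, so its roots have bounded height. Divide the characteristic polynomial by $X-\alpha$ and apply the quotient to $(t_j)$. We obtain a sequence $c\alpha^j$, with $c\ne0$, of bounded height for $0\le j\le j_0-d$. So $(j_0-d)\varepsilon(d)$ is bounded, which is false for large $l_0$.

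Suppose now that the identity component of $G/Q$ is solvable, with unipotent radical $U\ne1$. Modulo $[U,U]$, the group $G/Q$ is a semidirect product of a vector space by a group of semisimple elements. A normal subgroup of bounded index acts diagonally on this vector space. Projecting to an eigenline, we get a normal subgroup $\Gamma'\subset\Gamma$ of bounded index and an affine action of $\Gamma'$ on $K$ whose closure contains all translations.

The group $\Gamma'$ is generated by words of bounded length. Either two such words $v,v'$ do not commute in this action, or $\Gamma'$ acts by translations and one such word $v$ acts non-trivially. The quotient $\Gamma/\Gamma'$ is generated by a bounded set of the $f_i$. Choose two generators $f,f'$ outside this set and not occurring in $v,v'$. There are words $u,u'$ of bounded length in this set with $e=fu$ and $e'=f'u'$ in $\Gamma'$. All the pairs $(ew,e'w')$ with $w,w'\in\{1,v,v'\}$ are primitive. In the first case one of these pairs does not commute, and in the second case $e$ or $ev$ acts non-trivially. In both cases a special word of bounded length acts as a non-trivial translation. Its $q$-th power has infinite order, a contradiction.
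\end{proof}

\subsection*{The curves}
Let $\pi=\pi_1(\Sigma)$ and $\Gamma=\pi_1(\cH_+)$, and assume $g\ge2lr^2+J+2$. All twists are performed away from the base point. Consider the finitely many choices of the following data: two generators $f,f'$; two words $u,u'$ of length at most $J$; and a special word $w$ of length at most $l$, where $u,u',w$ are formed from the other $g-2$ generators. Put $e=fu$ and $e'=f'u'$. Together with the other generators, they form a basis of $\Gamma$.

Every automorphism of $\Gamma$ is induced by a homeomorphism of $\cH_+$ fixing the base point \cite{griffiths}. Transporting standard pictures, we obtain the following curves.
\begin{enumerate}
\item Two simple loops $a,b$ on $\Sigma$ which cross once and map to $e,e'$, and the separating curve $[a,b]$. The twist $\tau_a$ fixes $a$ and sends $b$ to $ba^{\pm1}$.
\item Two disjoint curves $\gamma,\gamma'$ such that $\tau_\gamma\tau_{\gamma'}^{-1}$ extends to $\cH_+$, sends $e$ to $ew$, and fixes the other elements of the basis. This is the slide of one foot of the handle $e$ along a simple loop representing $w$. We take a similar pair for $e'\mapsto e'w$.
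\end{enumerate}

List all these curves in a sequence $c_1,\ldots,c_p$, in which each pair $a,b$ occurs consecutively. Add curves so that cyclically consecutive terms intersect, and so that two consecutive terms are at distance at least $5$ in the curve graph. Arrange also that $c_1$ and $c_p$ are far from the disc sets $\mathcal D_-$ of $\cH_-$ and $\mathcal D_+$ of $\cH_+$ respectively. Repeat this sequence periodically up to a large multiple $m$ of $p$, to be fixed below.

Let us check hyperbolicity. The disc sets are quasi-convex \cite{masur2}. By the bounded geodesic image theorem \cite{masur1}, $\mathcal D_-$ and $\mathcal D_+$ have bounded projections to the annuli around $c_1$ and $c_m$. Take $\gamma_0\in\mathcal D_-$ and $\gamma_{m+1}\in\phi_n(\mathcal D_+)$, and put $\gamma_i=\tau_{c_1}^{n_1}\cdots\tau_{c_i}^{n_i}(c_i)$. The annular distance $d_{\gamma_i}(\gamma_{i-1},\gamma_{i+1})$ is at least $n_i-O(1)$. When all $n_i$ are large, Behrstock's inequality \cite{behrstock} shows inductively that $d_{\gamma_i}(\gamma_0,\gamma_{i-1})$ and $d_{\gamma_i}(\gamma_{i+1},\gamma_{m+1})$ are bounded. So $d_{\gamma_i}(\gamma_0,\gamma_{m+1})$ is large, and a geodesic from $\gamma_0$ to $\gamma_{m+1}$ passes within distance $1$ of every $\gamma_i$. The splitting of $M_n$ thus has distance at least $3$, and $M_n$ is hyperbolic by \cite{hempel} and geometrization.

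\subsection*{Free steps}
Let $n$, $\rho$, $G$, $G'$ be as in Proposition \ref{handle}. Restricting $\rho$ to the successive copies of $\Sigma$ gives representations $\rho_0,\ldots,\rho_m$ of $\pi$. They satisfy $\rho_i=\rho_{i-1}\circ\tau_{c_i}^{n_i}$, and $\rho_m$ factors through $\Gamma$. Join $c_i$ to the base point by a path which does not cross it, and put
\[x_i=\rho_{i-1}(c_i)=\rho_i(c_i),\qquad s_i=x_i^{n_i}.\]
The matrix $x_i$ is the image of a longitude. There is a map $\Phi_i$, given by words, such that $\rho'\circ\tau_{c_i}^q=\Phi_i(\rho',\rho'(c_i)^q)$ for all $\rho'$ and $q$. In particular $\rho_i=\Phi_i(\rho_{i-1},s_i)$ and $\rho_{i-1}=\Phi_i(\rho_i,s_i^{-1})$, so each $\rho_i$ is Zariski-dense in $G$.

Let $k_i\subset K$ be the algebraic closure of the field generated by the entries of $\rho_0$ and by the $n_j$ and the entries of $s_j$, for $j\le i$. The representation $\rho_i$ is defined over $k_i$. Let $X_i\subset\cM$ be the $\Q$-span of the eigenvalues of $x_i$, and put
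\[F_i=\sum_{j\le i}(X_j+n_jX_j),\qquad F_i^-=F_{i-1}+X_i.\]

\begin{lemma}\label{run}
Given $l'$, if $m$ is large in terms of $l'$, $g$ and $r$, there are an index $i_0\le m-l'$ and a $\Q$-subspace $\Theta\subset F_{i_0}$ with the following properties.
\begin{enumerate}
\item If $[z]\in\Theta$, then $z^{n_j}=1$ for all $j>i_0$.
\item Let $i_0<i\le i_0+l'$, and let $\alpha=(\alpha_k)$ be the eigenvalues of $x_i$. Let $\mathbb T_i$ be the torus defined by the equations $t^\chi=1$, for the integer vectors $\chi$ with $[\alpha^\chi]\in\Theta$. Then $(\alpha^{n_i},n_i)$ is a generic point of $\mathbb T_i\times\mathbb A^1$ over $k_{i-1}$.
\item For the same $i$, one has $\Rel(F_i^-)=\Rel(F_{i-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cR_i\subset F_i\otimes_\Q A$ be the submodule generated by the relations
\[\psi_j(x)=(n_jx)\otimes1-x\otimes n_j,\qquad x\in X_j,\ j\le i.\]
Put
\[\delta_i=2(\trdeg_\Q k_i-i)-\rk\cR_i-\dim\Rel(F_i).\]
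Theorem \ref{cores}(1) gives $\rk\cR_i\le\dim\Rel(F_i)\le\trdeg_\Q k_i-i$. So $\delta_i\ge0$, and clearly $\delta_0\le4gr^2$. Let $D_i$ be the degree of the greatest common divisor of the minors of order $\rk\cR_i$ of a generating matrix of $\cR_i$. We have $D_i\le ri$.

For a submodule $\cR$ of $F_m\otimes A$, let $\overline\cR$ be the set of $v$ such that $Pv,Qv\in\cR$ for two coprime non-zero polynomials $P,Q$. Equivalently, $v$ belongs to $\cR$ locally at each prime of height one. Coprime polynomials remain coprime under a general rational specialization of $n_{i+1},\ldots,n_m$, and such a specialization preserves $\cR_i$. Therefore:
\begin{itemize}
\item[$(*)$] If $v\in\overline{\cR_i}$, its coefficients as a polynomial in $n_{i+1},\ldots,n_m$ lie in $\overline{\cR_i}$, with multipliers $P,Q\in\Q[n_1,\ldots,n_i]$.
\end{itemize}
Let $\Theta_i=\{f\in F_i\mid f\otimes1\in\overline{\cR_i}\}$. If $[z]\in\Theta_i$, then $z^{P(n)}=z^{Q(n)}=1$ for two integer polynomials in $n_1,\ldots,n_i$ which are coprime over $\Q$. By admissibility, $z^{n_j}=1$ for all $j>i$.

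Let $X_i'=\{x\in X_i\mid n_ix\in F_i^-\}$ and $e_i=\dim X_i/X_i'=\dim F_i/F_i^-$. Put $\cR_i^-=\cR_{i-1}+A\,\psi_i(X_i')$. The image under $\psi_i$ of a complement of $X'_i$ generates a free module $\mathcal F$ of rank $e_i$, and
\[F_i\otimes A=(F_i^-\otimes A)\oplus\mathcal F,\qquad\cR_i=\cR_i^-\oplus\mathcal F.\]
Thus $\dim\Rel(F_i)=\dim\Rel(F_i^-)+e_i$, and $D_i$ can be computed from $\cR_i^-$. By \eqref{power}, $\trdeg(k_i/k_{i-1})\le e_i+1$. It follows that $\delta_i\le\delta_{i-1}$. In case of equality,
\begin{equation}\label{equality}
\trdeg(k_i/k_{i-1})=e_i+1,\qquad\Rel(F_i^-)=\Rel(F_{i-1}),
\end{equation}
and the modules $\cR_{i-1}\subset\cR_i^-$ have the same rank, so $D_i\le D_{i-1}$.

Call the step $i$ \emph{free} if $\delta_i=\delta_{i-1}$ and $D_i=D_{i-1}$. The sequence $\delta_i$ drops at most $4gr^2$ times. After a drop at time $i$, or after time $i=0$, at most $ri$ steps fail to be free before the next drop. Unless there are $l'$ consecutive free steps, the next drop or the end of the sequence occurs by time $i+(ri+1)l'$. This bounds $m$. So for large $m$, the steps $i_0<i\le i_0+l'$ are free for some $i_0$.

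At a free step, $\cR_i^-$ and $\cR_{i-1}$ agree at each prime of height one. Hence
\[\overline{\cR_i}\cap(F_i^-\otimes A)=\overline{\cR_{i-1}}.\]
For $x\in X_i'$ we get $\psi_i(x)\in\overline{\cR_{i-1}}$, so $x\in\Theta_{i-1}$ by $(*)$. Since $n_i$ kills $\Theta_{i-1}$, this gives $X_i'=X_i\cap\Theta_{i-1}$. Next, let $f+n_ix\in\Theta_i$, with $f\in F_i^-$ and $x\in X_i$. Subtracting $\psi_i(x)$, we get $f\otimes1+x\otimes n_i\in\overline{\cR_{i-1}}$. By $(*)$, $f$ and $x$ lie in $\Theta_{i-1}$. Hence $\Theta_i=\Theta_{i-1}$.

Take $\Theta=\Theta_{i_0}$. We have proved (1) and (3). The vectors $\chi$ in (2) form a saturated lattice of corank $e_i$, so $\mathbb T_i$ is a torus of dimension $e_i$. It contains $\alpha^{n_i}$ by (1), and (2) follows from \eqref{equality}.
\end{proof}

Take $l'=2p(2gr^2+1)$ and fix $m$ accordingly. Let $k=k_{i_0}$, and let $O_i\subset\Hom(\pi,G)$ be the locus of $\rho_i$ over $k$.

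\begin{lemma}\label{orbit}
There is a block of $2p$ consecutive indices $i$ in $(i_0,i_0+l']$ for which $O_{i-1}=O_i=O$. Moreover, $O(K)$ is invariant under $\tau_{c_j}^q$ for every $j$, whenever $q\in\sZ$ is a multiple of one of $n_{i_0+1},\ldots,n_m$.
\end{lemma}
\begin{proof}
Write $x_i=(\sum\alpha_k\Pi_k)\exp\nu$ and consider
\begin{equation}\label{flow}
\Phi_i\Big(\rho_{i-1},\big(\textstyle\sum t_k\Pi_k\big)\exp(t'\nu)\Big),\qquad(t,t')\in\mathbb T_i\times\mathbb A^1.
\end{equation}
By Lemma \ref{run}(2), $\rho_i$ is its value at a generic point over $k_{i-1}$. Its value at $(1,0)$ is $\rho_{i-1}$. So $O_{i-1}\subset O_i$. These irreducible varieties have dimension at most $2gr^2$, which gives the block.

Every curve of the sequence equals $c_i$ for some $i$ in the block. Let $O'$ be the locus over $k$ of $(\rho_{i-1},\alpha,\Pi,\nu)$. Formula \eqref{flow} defines a morphism $O'\times\mathbb T_i\times\mathbb A^1\to O$. The monomials $\alpha^\chi$ with class in $\Theta$ lie in $k$, so they are constant on $O'$, and their $q$-th powers are $1$. Hence $(\alpha^q,q)\in\mathbb T_i\times\mathbb A^1$ at every point of $O'(K)$. By \eqref{power}, $\tau_{c_i}^q$ sends the $K$-points of a dense open subset of $O$ into $O$. Termwise, it is an automorphism of $\Hom(\pi,\GL_r)$, so it preserves $O$.
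\end{proof}

\begin{proof}[Proof of Proposition \ref{handle}]
Let $\varpi:O\to\Hom(\pi,G/G^+)$ be the projection. Let $O^\circ$ be the open set of smooth points where $d\varpi$ has maximal rank. Termwise, the twists of Lemma \ref{orbit} are automorphisms commuting with $\varpi$, so they preserve $O^\circ$. For $i$ in the block, the generic point $\rho_i$ lies in $O^\circ$. Applying the later twists, we get $\rho_m\in O^\circ(K)$.

Apply Lemma \ref{words} to $\rho_m:\Gamma\to G$ and $q=n_{i_0+1}$. At most $r^2$ special words $w$ are needed. At most $J$ of the generators suffice to generate $G/G'$. Choose $f,f'$ outside all the generators used so far, then words $u,u'$ as above such that $e=fu$ and $e'=f'u'$ map into $G'$. Let $a,b$ be the corresponding loops, and let $Z$ be the closure of the image of
\[\mathrm{ev}:O\to G\times G,\qquad\rho'\mapsto(\rho'(a),\rho'(b)).\]
It is irreducible and meets $G'\times G'$, so it is contained in $G'\times G'$.

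By Lemma \ref{orbit}, $O$ is invariant under $\tau_\gamma^{qj}\tau_{\gamma'}^{-qj}$ for $j\in\Z$. So it contains the representations of $\Gamma$ obtained from $\rho_m$ by multiplying $\rho_m(e)$ by an element of the closure of $\langle\rho_m(w)^q\rangle$, the other basis elements being fixed. The same holds for $e'$. Taking linear combinations of tangent vectors, we see that $d\,\mathrm{ev}$ maps $\ker d\varpi$ onto $\Lie G^+\oplus\Lie G^+$ at $\rho_m$. On $O^\circ$, the kernel of $d\varpi$ is a vector bundle, which $d\,\mathrm{ev}$ maps into that space. Surjectivity therefore holds at the generic point. So $Z$ is generically tangent to the cosets of the connected group $G^+\times G^+$, and is stable under it.

Choose $i$ and $i+1$ in the block with $c_i=a$ and $c_{i+1}=b$. Then $(x_i,x_{i+1})=\mathrm{ev}(\rho_i)$ is generic in $Z$, and we take $\lambda$ with $\rho(\lambda)=x_{i+1}$. An index of the block with curve $[a,b]$ gives $\lambda'$. This proves (1).

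We now prove (2). We may assume that $V$ is defined over $k$. Let $y'$, $y$, $s$ be the images of $x_i$, $x_{i+1}$, $s_i$ in $\GL(V)$. Since $y$ acts on $S$ by an inner automorphism, $y=zy_0$, with $y_0\in S$ and $z$ a semisimple element centralizing $S$. The locus of $y$ is stable under $S$, so $y_0$ is generic in $S$ over $k(z)$. Let $T$ be the maximal torus of $S$ containing $y_0$. A non-trivial character of $T$ takes at $y_0$ a value transcendental over $k(z)$. Hence $T$ acts by scalars on the eigenspaces of $y$, and a monomial in the eigenvalues of $y$ which lies in $k$ defines the trivial character of $T$. The same holds for $y'$, with a maximal torus $T'$. In particular, the image of $\mathbb T_i$ in $\GL(V)$ contains $T'$.

Let $\theta\in\Lie T'$ be a cocharacter, and lift it to a rational vector in $\Lie\mathbb T_i$. By Lemma \ref{run}(2), this vector defines a derivation $D$ of $k_i$ over $k_{i-1}(n_i)$. It satisfies $s^{-1}Ds=\theta$, and $Dz/z\in\Q$ whenever $[z]\in F_i$. As $x_{i+1}=\rho_{i-1}(b)s_i^{\pm1}$, we have $y^{-1}Dy=\pm\theta$.

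Write $y=\sum\beta_k\Pi_k$ and let $\chi$ be an integer vector with $[\beta^\chi]\in F_i$. Put $Y=\sum\chi_k\Pi_k/\rk\Pi_k$. The formula for the derivative of an eigenvalue gives
\[\Tr(Y\theta)=\pm D(\beta^\chi)/\beta^\chi\in\Q.\]
So $\Tr(Y\theta)$ is a constant function on the locus over $k$ of the tuple formed by $y'$, $y$ and their eigenvalues. This locus is a component of a finite cover of the locus of $(y',y)$. Since $S$ is connected, it is stable under conjugation of $y$ by $S$. Hence $\Tr(Y\,\sigma\theta\sigma^{-1})$ does not depend on $\sigma\in S$. As $S$ is semisimple and $\theta$ is arbitrary, $Y$ is orthogonal to $\Lie S$. In particular, $\chi$ vanishes on $\Lie T$.

Finally, consider an $L$-linear relation between the $[\beta_k]$ in $\cM\otimes_AL$. It gives an element of $\Rel(F_{i+1}^-)$, which lies in $F_i\otimes L$ by Lemma \ref{run}(3). So the relation is an $L$-linear combination of vectors $\chi$ as above, and it vanishes on $\Lie T$. Therefore, for every cocharacter $\sum\theta_k\Pi_k$ of $T$, the assignment $[\beta_k]\mapsto\theta_k$ extends to a logarithm. This proves (2).
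\end{proof}

\section{Points of bounded height}\label{dio}

We now prove Theorems \ref{cores} and \ref{cores_intro}. The logarithmic Weil height $h$ extends termwise to $K$, with values in the ultrapower of $\mathbb R$. The usual inequalities for the heights of sums, products and roots of polynomials show that the elements of finite height form an algebraically closed field $K_b$. For infinite $h_0$, so do the elements $z$ with $h(z)/h_0$ infinitesimal.

\begin{lemma}\label{disjoint}
The fields $K_b$ and $\sQ$ are linearly disjoint over $\Q$.
\end{lemma}
\begin{proof}
Otherwise, take a relation $\sum a_jz_j=0$ of minimal length, where the $a_j\in\sQ$ are linearly independent over $\Q$, the $z_j$ lie in $K_b$, and $z_1=1$. A sequence of automorphisms of $\Qb$ acts on $K$, fixes $\sQ$ and preserves $K_b$. By minimality it fixes each $z_j$. So the $z_j$ are termwise rational and of bounded height. They lie in $\Q$ by Northcott's theorem, a contradiction.
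\end{proof}

\begin{proposition}\label{bounded}
Let the $n_i\in\sZ$ be positive and infinite, and let $\rho$ be a representation of $E_n$ in $\GL_r(K)$. Then the eigenvalues of all $\rho(\lambda_i)$ and $\rho(\mu_i)$ lie in $K_b$.
\end{proposition}
\begin{proof}
Adding the dual representation, we may assume that $\det\rho=1$. List the pairs $(\alpha_j,\sigma_j)$, where $\alpha_j$ runs through the eigenvalues of all the $\rho(\lambda_i)$ with multiplicity, and $\sigma_j=\alpha_j^{n_i}$.

The class of $\partial E$ vanishes in $H_2(\SL(K),\Z)=K_2(K)$. The class of a boundary torus is the commutator of lifts of $\rho(\lambda_i)$ and $\rho(\mu_i)$ to the Steinberg group. We may take these matrices upper triangular. The unitriangular group lifts to a normal subgroup of the preimage of the triangular group, so the commutator depends only on the diagonal parts. By \cite[\S\S8--9]{milnor}, we obtain
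\[\prod_j\{\alpha_j,\sigma_j\}=1\quad\text{in }K_2(K).\]

Suppose that $h_0=\max h(\sigma_j)$ is infinite. Let $K'$ be the field of elements $z$ with $h(z)/h_0$ infinitesimal. It contains all the $\alpha_j$. The set $I$ of indices with $\sigma_j\notin K'$ is not empty. The relation above holds in $K_2(K'')$ for some finitely generated extension $K''$ of $K'$. For each discrete valuation $v$ of $K''/K'$, the tame symbol gives $\prod_{j\in I}\alpha_j^{v(\sigma_j)}=1$.

Let $\Pi$ be the orthogonal projection of $\Q^I$ onto the space orthogonal to all the vectors $(v(\sigma_j))_{j\in I}$. View $\alpha=([\alpha_j])$ and $\sigma=([\sigma_j])$ as elements of $\cM^I$. We have just seen that $\Pi\alpha=\alpha$. An element of $K''$ with no zero or pole lies in $K'$, so the entries of $\Pi\sigma$ have height infinitesimal with respect to $h_0$.

Termwise, the height is a norm on the real span of the $\alpha_j$ in $\Qb^\times\otimes\mathbb R$. By John's theorem, it is equivalent to a Euclidean norm $|\cdot|$, with constants depending only on $|I|$. Put $a=\max_{j\in I}|\alpha_j|>0$. Each $\sigma_j$ is a positive multiple of $\alpha_j$, so
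\[\sum_{j\in I}|\alpha_j|\,|\sigma_j|=\langle\alpha,\sigma\rangle=\langle\alpha,\Pi\sigma\rangle.\]
After division by $ah_0$, the right-hand side is infinitesimal and the left-hand side is not. This is a contradiction.
\end{proof}

We will use two known results. Let $X\subset\Gm^p$ be an irreducible variety over $\Qb$. An irreducible subvariety $Y\subset X$ is \emph{torsion-anomalous} if it lies in an algebraic subgroup of codimension $d$ with $\dim Y\ge\max(1,\dim X-d+1)$. Bombieri, Masser and Zannier proved the following \cite[Lemma 8.1]{bmz}: for any given bound on the height, only finitely many points of $X$ lie in a subgroup of codimension greater than $\dim X$ and on no torsion-anomalous subvariety.

Ax's theorem \cite[Theorem 3]{ax} concerns germs of holomorphic functions $y_1,\ldots,y_d$ which are linearly independent over $\Q$ modulo constants. It states that $\trdeg_\C\C(y,e^y)$ is at least $d$ plus the rank of their Jacobian matrix.

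\begin{proposition}\label{transverse}
Let $z_1,\ldots,z_p\in K_b^\times$ satisfy no multiplicative relation with exponents in $\Z$. Let $\Lambda\subset\sQ^p$ be the $\sQ$-span of the $a\in\sZ^p$ with $z^a=1$. Then the map
\[\Lambda\otimes_{\sQ}K\to\Omega_{K/\sQ},\qquad a\mapsto\omega_a=\sum_ja_j\frac{dz_j}{z_j}\]
is injective.
\end{proposition}
\begin{proof}
Let $X$ be the locus of $z$ over $\Qb$. By Lemma \ref{disjoint}, $z$ remains generic in $X$ over the compositum of $\Qb$ and $\sQ$. So we must show that the forms $\omega_a$ have rank $\dim\Lambda$ on $T_zX$. We argue by induction on $p$, and suppose that the rank is smaller.

We first find a subspace $\Lambda'\subset\Lambda$, of dimension $d$, whose forms have rank $d'<\min(d,\dim X)$ on $T_zX$. If $\Lambda$ itself does not qualify, then $\dim\Lambda>\dim X$. In that case $z$ is not defined over $\Qb$, since otherwise $\Lambda$ would be zero. Its terms have bounded height and leave every finite set. By \cite{bmz}, almost all of them lie on a torsion-anomalous subvariety $Y$. Let $\Lambda'$ be the limit of the spaces of equations of the corresponding subgroups. Its forms vanish on $T_zY$, so $d'\le\dim X-\dim Y<\min(d,\dim X)$.

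Embed a finitely generated field of definition of $\Lambda'$ in $\C$. The closed forms $\omega_a$, for $a\in\Lambda'$, define a foliation of an open subset of $X(\C)$, with leaves of dimension $\dim X-d'>0$. Take a germ of leaf $\mathcal L$ at a point which is generic over $\Qb$. Let $T$ be the smallest subtorus with a coset containing $\mathcal L$. It is not trivial. Let $\bar X$ be the closure of the image of $X$ in $\Gm^p/T$, and let $d''$ be the dimension of the subspace of $\Lambda'$ vanishing on $\Lie T$.

On $\mathcal L$, the logarithms of the coordinates stay in an affine space of dimension $\dim T-d+d''$. The coordinates themselves stay in a generic fiber of $X\to\bar X$. Ax's theorem gives
\[\dim T+(\dim X-d')\le(\dim T-d+d'')+(\dim X-\dim\bar X).\]
Hence $d''\ge\dim\bar X+d-d'>\dim\bar X$. But the image of $z$ in $\Gm^p/T$ satisfies the hypothesis of the proposition, has locus $\bar X$, and has at least $d''$ independent relations. This contradicts the induction hypothesis.
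\end{proof}

\begin{proof}[Proof of Theorem \ref{cores}]
By Proposition \ref{bounded}, the peripheral eigenvalues lie in $K_b$. In (1), we may assume that the $[z_j]$ form a basis of $F$. Then $\Rel(F)\subset L^p\cap\Lambda$. By Proposition \ref{transverse}, a basis of $\Rel(F)$ gives linearly independent forms in $\Omega_{L(z)/L}$. This proves (1).

For (2), we may assume that $\lambda=\lambda_i$. Let $D$ be a derivation of $K$, and let $\iota:K\to K[\epsilon]$ be the ring homomorphism $z\mapsto z+\epsilon Dz$, where $\epsilon^2=0$. Since $G$ is defined over $\Qb$, we have $\iota\circ\rho=(1+\epsilon u)\rho$ for a cocycle $u$ of $\pi_1(E)$ with values in $\fg\otimes K$. The cup product of $u$ and $\eta$ is a class on $E$, so it evaluates to zero on $\partial E$.

We compute it termwise on the $j$-th torus, in the basis $(\mu_j\lambda_j^{-n_j},\lambda_j)$. Both $\rho$ and $\eta$ are trivial on the first basis element. Thus
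\begin{equation}\label{stokes}
\sum_j\langle\eta(\lambda_j),\theta_j\rangle=0,\qquad\text{where }\theta_j=u(\mu_j\lambda_j^{-n_j}).
\end{equation}
Write $\rho(\lambda_j)=(\sum\alpha_k\Pi_k)\exp\nu$ and $\sigma_k=\alpha_k^{n_j}$. By \eqref{power},
\begin{align*}
\iota(\rho(\mu_j))&=\Big(\sum\iota(\sigma_k)\,\iota(\Pi_k)\Big)\exp\big(\iota(n_j)\,\iota(\nu)\big),\\
\iota(\rho(\lambda_j))^{n_j}&=\Big(\sum\iota(\alpha_k)^{n_j}\,\iota(\Pi_k)\Big)\exp\big(n_j\,\iota(\nu)\big).
\end{align*}
The quotient of these two matrices is $1+\epsilon\theta_j$, whence
\begin{equation}\label{theta}
\theta_j=\sum_k\Big(\frac{D\sigma_k}{\sigma_k}-n_j\frac{D\alpha_k}{\alpha_k}\Big)\Pi_k+(Dn_j)\,\nu.
\end{equation}

By Lemma \ref{disjoint}, the $n_j$ are algebraically independent over $K_b$. So there is a derivation $D$ over $K_b$ with $Dn_j=\delta_{ij}$. For this $D$, equations \eqref{stokes} and \eqref{theta} give $\langle\eta(\lambda_i),\log x_u\rangle=0$.

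Now let $\ell$ be a logarithm. Let $F$ be spanned by all the peripheral eigenvalues, with basis $[z_1],\ldots,[z_p]$. For $a\in\Rel(F)\subset L^p$, put
\[\varphi(a)=-\sum_k\frac{\partial a_k}{\partial n_i}\,\ell([z_k]).\]
This map is $L$-linear, because $\sum a_k\ell([z_k])=0$ on $\Rel(F)$. By Proposition \ref{transverse}, there is a derivation $D$ of $K$ over $\sQ$ with $\sum a_kDz_k/z_k=\varphi(a)$ for all $a\in\Rel(F)$. Applying this to the relation $[\sigma_k]\otimes1-[\alpha_k]\otimes n_j$, we get
\[\frac{D\sigma_k}{\sigma_k}-n_j\frac{D\alpha_k}{\alpha_k}=\delta_{ij}\,\ell([\alpha_k]).\]
So $\theta_j=\delta_{ij}\ell(x)$, and \eqref{stokes} gives $\langle\eta(\lambda_i),\ell(x)\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cores_intro}]
For $x\in G(\Qb)$, the Lie algebra of the closure of $\langle x\rangle$ is spanned by $\log x_u$ and the matrices $\ell(x)$, where $\ell$ runs through the homomorphisms $\Qb^\times\to\Q$. If no polynomial $\Delta$ worked, there would be a sequence of counterexamples whose limit $n$ is general. The limit of a sequence of homomorphisms $\Qb^\times\to\Q$ is a logarithm, so this would contradict Theorem \ref{cores}(2).
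\end{proof}

\end{document}
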